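\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,cite}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pole}{\operatorname{pole}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Symplectic embeddings of the lagrangian bidisk\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

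\begin{abstract}
We determine all convex toric domains into which the lagrangian product of two open $n$-dimensional unit balls symplectically embeds, for every $n\ge2$. The first $n$ Ekeland--Hofer capacities of this product are the perimeters of the regular polygons with $2,3,\dots,n+1$ vertices inscribed in the unit circle, and they are the only obstructions. In particular, the smallest ball into which the product embeds has capacity $2(n+1)\sin\frac{\pi}{n+1}$. This extends a four-dimensional theorem of Ramos. The embeddings come from an inequality for algebraic curves through a node of a hypersurface.
\end{abstract}

\section{Introduction}

In dimension four, ECH capacities decide many symplectic embedding problems. In higher dimensions far fewer problems have been solved, especially when the optimal embedding is not an inclusion. This paper solves one such family of problems in all dimensions.

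Our obstructions are the Ekeland--Hofer capacities $c_1(X)\le c_2(X)\le\dots$ of a set $X\subset\C^n$, see \cite{eh1,eh2}. Writing $\hookrightarrow$ for a symplectic embedding, we have:
\begin{enumerate}[(i)]
\item $c_k(aX)=a^2c_k(X)$ and $c_k(\overline X)=c_k(X)$.
\item If $U$ is open and bounded, $a\overline U\subset U$ for $0\le a<1$, and $U\hookrightarrow X$, then $c_k(U)\le c_k(X)$.
\item For the ellipsoid $E(a_1,\dots,a_n)$ defined below, $c_k$ is the $k$-th smallest positive integer multiple of the numbers $a_j$, counted with repetitions.
\end{enumerate}
On star-shaped domains they agree with the Gutt--Hutchings capacities \cite{gh,gr}.

Throughout, $n\ge2$. We write points of $\C^n$ as $z=p+iq$ and use the form $\omega=\sum_j dp_j\wedge dq_j$. The \emph{lagrangian bidisk} of dimension $2n$ is
\[P_L^n=\{p+iq\in\C^n\,|\,|p|\le1,\ |q|\le1\}.\]
Ellipsoids and polydisks are the sets
\begin{align*}
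E(a_1,\dots,a_n)&=\Big\{z\in\C^n\,\Big|\,\sum_j\frac{\pi|z_j|^2}{a_j}\le1\Big\},\\
P(a_1,\dots,a_n)&=\{z\in\C^n\,|\,\pi|z_j|^2\le a_j\text{ for all }j\},
\end{align*}
and $B^{2n}(a)=E(a,\dots,a)$. They are examples of convex toric domains, whose definition is recalled in \S\ref{sub:toric}. Let
\[\ell_k=2(k+1)\sin\frac{\pi}{k+1}.\]
This sequence begins with $4,\ 3\sqrt3,\ 4\sqrt2$ and increases to $2\pi$.

\begin{thm}\label{thm:main}
We have $c_k(P_L^n)=\ell_k$ for $k=1,\dots,n$, and these $n$ capacities are a sharp obstruction to embedding $\interior(P_L^n)$ into any convex toric domain $X\subset\C^n$:
\[\interior(P_L^n)\hookrightarrow X\quad\Longleftrightarrow\quad c_k(X)\ge\ell_k\ \text{ for }k=1,\dots,n.\]
In particular, for $a_1\le\dots\le a_n$,
\begin{enumerate}[(a)]
\item $\interior(P_L^n)\hookrightarrow B^{2n}(a)$ if and only if $a\ge2(n+1)\sin\frac{\pi}{n+1}$,
\item $\interior(P_L^n)\hookrightarrow E(a_1,\dots,a_n)$ if and only if $a_k\ge\ell_k$ for every $k$,
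\item $\interior(P_L^n)\hookrightarrow P(a_1,\dots,a_n)$ if and only if $a_1\ge4$.
\end{enumerate}
\end{thm}

\begin{rmk}
For $n=2$, parts (a)--(c) are the main theorem of Ramos \cite{ramos}, which answered a question of Ostrover \cite{ost}. Together with \cite{cg}, his work shows that the infinitely many ECH capacities decide the embedding of $\interior(P_L^2)$ into any convex toric domain. Theorem \ref{thm:main} reduces this to two inequalities, and its proof does not use ECH. Part (c) is elementary in all dimensions, given Gromov's non-squeezing theorem.
\end{rmk}

\begin{rmk}
Still in dimension four, Ostrover and Ramos \cite{or} found the smallest ball for $\ell_p$-sums of two disks, and capacities of $P_L^2$ were computed in \cite{bfp,kl}. In higher dimensions, Ramos and Sepe \cite{rs} treated embeddings between other lagrangian products. The largest ball \emph{inside} $P_L^n$ is known to have capacity $4$; see \cite{brocic}, and the recent preprint \cite{openai} for all symmetric polar products. To our knowledge, (a) and (b) were not known for any $n\ge3$.
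\end{rmk}

\subsection{Toric domains}\label{sub:toric}

Let $\Omega\subset\R^n_{\ge0}$ be compact and convex with non-empty interior, and suppose that $m'\in\Omega$ whenever $m\in\Omega$ and $0\le m'\le m$. Inequalities between vectors are meant coordinatewise. Following \cite{gh}, we call
\[X_\Omega=\{z\in\C^n\,|\,\pi(|z_1|^2,\dots,|z_n|^2)\in\Omega\}\]
a \emph{convex toric domain}. For $k=1,\dots,n$ we let
\[b_k(X_\Omega)=\min_{|S|=k}\ \max_{m\in\Omega}\ \sum_{j\in S}m_j,\]
where $S$ ranges over subsets of $\{1,\dots,n\}$. After a permutation of the coordinates, $X_\Omega$ lies in $B^{2k}(b_k)\times\C^{n-k}$. Enclosing bounded sets in long ellipsoids, we see from (iii) that
\begin{equation}\label{eq:cb}
c_k(B^{2k}(a)\times\C^{n-k})\le a,\qquad\text{and so}\qquad c_k(X_\Omega)\le b_k(X_\Omega).
\end{equation}
The next result reduces the construction of embeddings in Theorem \ref{thm:main} to a single ellipsoid.

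\begin{prop}\label{prop:toric}
If $X$ is a convex toric domain, then
\[\interior(E(b_1(X),\dots,b_n(X)))\hookrightarrow\interior(X).\]
\end{prop}

This is a toric counterpart of two results on projective manifolds, from which we take the idea of its proof. Fulger and Lozovanu \cite{fl} find the largest simplex in a generic infinitesimal Newton--Okounkov body, and Witt Nystr\"om \cite{wn} turns such bodies into K\"ahler embeddings.

\subsection{The boundary of $P_L^n$ and regular polygons}

Let $v(z)=|p\wedge q|=\sqrt{|p|^2|q|^2-(p\cdot q)^2}$ be the length of the angular momentum. We define
\[\kappa(v)=4\sqrt{1-v^2}+4v\arcsin v,\qquad W=\{z\in\C^n\,|\,v(z)<1,\ \pi|z|^2<\kappa(v(z))\}.\]
Both $W$ and $P_L^n$ are invariant under $O(n)\subset U(n)$, but $W$ is also invariant under multiplication by unit complex numbers.

\begin{thm}\label{thm:symp}
The domains $\interior(P_L^n)$ and $W$ are symplectomorphic.
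\end{thm}

For $n=2$, a unitary change of coordinates turns $W$ into the interior of the concave toric domain of \cite[Theorem 3]{ramos}, so this case is due to Ramos.

The characteristics of $\partial P_L^n$ describe billiard trajectories in a round ball, and $\ell_k$ is the length of a trajectory that follows an inscribed regular $(k+1)$-gon. We will show that each of these families of polygons accounts for at most one capacity, which gives the following bound.

\begin{prop}\label{prop:cap}
For every $k\ge1$, we have $c_k(P_L^n)\ge\ell_k$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

The central construction of this paper is the following.

\begin{prop}\label{prop:emb}
$W\hookrightarrow\interior(E(\ell_1,\dots,\ell_n))$.
\end{prop}

McDuff and Polterovich \cite{mp} obtained symplectic balls from ample classes on the blow-up of a point. We obtain $W$ by blowing up an ideal attached to the node at the origin of the hypersurface $\{F=0\}$, where
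\begin{equation}\label{eq:F}
F(z)=z_1^2+\dots+z_n^2+z_1z_2^2+\sum_{k=3}^nz_k^{k+1}.
\end{equation}
The required positivity is checked on curves, by counting zeros and poles.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\interior(P_L^n)\hookrightarrow X$, then $c_k(X)\ge\ell_k$ for $k\le n$, by Proposition \ref{prop:cap}. These inequalities imply $b_k(X)\ge\ell_k$ for $k\le n$, by \eqref{eq:cb}. If the latter hold, then Theorem \ref{thm:symp} and Propositions \ref{prop:emb} and \ref{prop:toric} give
\[\interior(P_L^n)\cong W\hookrightarrow\interior(E(\ell_1,\dots,\ell_n))\subset\interior(E(b_1(X),\dots,b_n(X)))\hookrightarrow X.\]
So the three conditions are equivalent. Parts (a)--(c) follow, since $b_k=a_k$ for the ellipsoid and $b_k=a_1+\dots+a_k$ for the polydisk. Finally, for $k\le n$,
\[\ell_k\le c_k(P_L^n)\le c_k(E(\ell_1,\dots,\ell_n))\le\ell_k.\qedhere\]
\end{proof}

\subsection{Cylinders and stabilization}

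The same results settle two problems with unbounded targets.

\begin{cor}
Let $1\le k\le n$, let $N\ge0$, and let $X\subset\C^n$ be a convex toric domain. Then
\begin{enumerate}[(a)]
\item $\interior(P_L^n)\hookrightarrow B^{2k}(a)\times\C^{n-k}$ if and only if $a\ge\ell_k$,
\item $\interior(P_L^n)\times\C^N\hookrightarrow X\times\C^N$ if and only if $\interior(P_L^n)\hookrightarrow X$.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), necessity follows from \eqref{eq:cb}, and sufficiency from the inclusion $E(\ell_1,\dots,\ell_n)\subset B^{2k}(\ell_k)\times\C^{n-k}$. For (b), note that $P_L^{n+N}\subset P_L^n\times\C^N$. So a stabilized embedding and part (a) in $\C^{n+N}$ give $b_j(X)\ge\ell_j$ for all $j\le n$, whence $\interior(P_L^n)\hookrightarrow X$. The converse is clear.
\end{proof}

\subsection{Outline of the paper}

Theorem \ref{thm:symp} is proved in \S\ref{sec:symp} and Proposition \ref{prop:cap} in \S\ref{sec:cap}. In \S\ref{sec:glue} we give a criterion that produces a symplectic embedding from polynomials with a prescribed singularity. We apply it in \S\ref{sec:emb} to prove Proposition \ref{prop:emb}, and in \S\ref{sec:toric} to prove Proposition \ref{prop:toric}.

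\section{A circular domain and the lagrangian bidisk}\label{sec:symp}

\subsection{The invariant coordinates}

We use the $O(n)$-invariant functions
\[Q=\sum_jz_j^2=|p|^2-|q|^2+2i\,p\cdot q,\qquad r=|z|^2,\qquad\sigma=v^2=\frac{r^2-|Q|^2}{4},\]
and $\theta=\arg Q$, which is defined where $Q\ne0$. Thus $r\ge2\sqrt\sigma$, with equality exactly on $\{Q=0\}$.

Our convention for Hamiltonian vector fields is $X_H=i\nabla H$. The flow of $r$ is $z\mapsto e^{2is}z$, and along it $\dot\theta=4$. The function $\sigma$ Poisson commutes with every $O(n)$-invariant function, because angular momentum is conserved. Hence the flow of a Hamiltonian $H(\sigma,r,\theta)$ satisfies
\begin{equation}\label{eq:ham}
\dot\sigma=0,\qquad\dot\theta=4\,\partial_rH,\qquad\dot r=-4\,\partial_\theta H.
\end{equation}

\subsection{The symplectomorphism}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
Step 1: We foliate $\interior(P_L^n)$ by graphs of $r$ over $(\sigma,\theta)$.

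The product $(1-|p|^2)(1-|q|^2)$ equals
\[\delta(\sigma,r,\theta)=1-r+\sigma+\tfrac14(r^2-4\sigma)\sin^2\theta.\]
So $\interior(P_L^n)=\{\sigma<1,\ r<2,\ \delta>0\}$. We regard $\delta$ as a function of arbitrary real numbers $\sigma<1$ and $r\le2$. We have $\partial_r\delta<0$ for $r<2$, while $\delta\le0$ at $r=2$ and $\delta\to\infty$ as $r\to-\infty$. So $\delta$ has a unique zero $r=R(\sigma,\theta)\le2$, and it is positive exactly for $r<R$.

Choose a smooth non-increasing function $\chi:(0,\infty)\to[0,\infty)$ that vanishes on $[1/4,\infty)$ and tends to $\infty$ at $0$. For fixed $(\sigma,\theta)$, the map
\[r\mapsto c=r+\chi\big(\delta/(1-\sigma)^2\big)\]
is an increasing diffeomorphism from $(-\infty,R)$ onto $\R$. Denote its inverse by $r=\rho(\sigma,c,\theta)$. Then $\rho$ is smooth, $\rho\le c$, $\partial_c\rho>0$, and $\rho\to R$ as $c\to\infty$. If $0\le\sigma<1$ and $r=2\sqrt\sigma$, then $\delta/(1-\sigma)^2=(1+\sqrt\sigma)^{-2}>1/4$. Therefore
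\begin{equation}\label{eq:near}
\rho(\sigma,c,\theta)=c\quad\text{for all $\theta$ and all $(\sigma,c)$ near }\{0\le\sigma<1,\ c=2\sqrt\sigma\}.
\end{equation}

Step 2: We straighten these graphs by a Hamiltonian isotopy.

Let $\bar\rho(\sigma,c)$ and $\bar R(\sigma)$ be the averages of $\rho$ and $R$ over $\theta$, and let $\rho_s=(1-s)\bar\rho+s\rho$. Let $U\subset[0,1]\times\C^n$ be the set of pairs $(s,z)$ such that $\sigma<1$ and
\begin{equation}\label{eq:graph}
r=\rho_s(\sigma,c,\theta)\quad\text{for some }c\in\R.
\end{equation}
Near the points with $Q=0$ and $\sigma<1$, this holds with $c=r$ and any $\theta$, by \eqref{eq:near}. Since $\partial_c\rho_s>0$, the set $U$ is open and $c=c(s,z)$ is a well-defined smooth function on it. The slices of $U$ at the two ends are $U_1=\interior(P_L^n)$ and, by monotone convergence, $U_0=\{\sigma<1,\ r<\bar R(\sigma)\}$. We define
\[H_s(z)=-\frac14\int_0^{\theta(z)}(\rho-\bar\rho)\big(\sigma(z),c(s,z),\theta'\big)\,d\theta'.\]
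The integrand has mean zero, and it vanishes for $z$ near $\{Q=0\}$. So $H$ is smooth on $U$. Differentiating it along the graph \eqref{eq:graph}, with $s$, $\sigma$ and $c$ fixed, gives
\[4\,\partial_rH_s\,\partial_\theta\rho_s+4\,\partial_\theta H_s=-\partial_s\rho_s.\]
By \eqref{eq:ham} and \eqref{eq:graph}, along a trajectory of $H_s$ we then have
\[\partial_c\rho_s\,\dot c=\dot r-\partial_\theta\rho_s\,\dot\theta-\partial_s\rho_s=0.\]
Thus $\sigma$ and $c$ are conserved. Their common level sets in $U$ are compact, so every trajectory exists for all $s\in[0,1]$. The flow is therefore a symplectomorphism from $U_0$ onto $U_1$.

Step 3: We check that $U_0=W$.

Fix $v=\sqrt\sigma=\cos\beta$ with $0<\beta\le\pi/2$. Since $R$ depends on $\theta$ only through $\sin^2\theta$, we have $\pi\bar R=2\int_0^{\pi/2}R\,d\theta$. The arc $r=R$, $0\le\theta\le\pi/2$, consists of the points with $|p|=1$ and $\xi=p\cdot q\in[0,\sin\beta]$. On it,
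\[R=1+v^2+\xi^2,\qquad Q=(1+v+i\xi)(1-v+i\xi).\]
So $\theta=\theta_++\theta_-$ with $\theta_\pm=\arctan\frac{\xi}{1\pm v}$. These two angles increase from $0$ to $\beta/2$ and to $(\pi-\beta)/2$, respectively. From $R=(1\pm v)^2+\xi^2\mp2v$ we get $R\,d\theta_\pm=(1\pm v)\,d\xi\mp2v\,d\theta_\pm$. Adding and integrating,
\[\pi\bar R=4\sin\beta+(2\pi-4\beta)\cos\beta=\kappa(v).\qedhere\]
\end{proof}

\subsection{The concavity of $W$}

Define the non-negative functions
\[x=\frac\pi2(r-2v),\qquad y=2\pi v,\]
so that $\pi r=2x+y$. For $0\le\beta\le\pi/2$ and $t\ge2$, let
\[(x_\beta,y_\beta)=(2\sin\beta-2\beta\cos\beta,\ 2\pi\cos\beta),\qquad h(t)=2t\sin\frac\pi t.\]
Note that $\ell_k=h(k+1)$. The derivative of $tx_\beta+y_\beta$ with respect to $\beta$ is $2(t\beta-\pi)\sin\beta$. Hence
\begin{equation}\label{eq:h}
h(t)=\min_\beta\,(tx_\beta+y_\beta),\quad\text{and the minimum is attained at }\beta=\pi/t.
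\end{equation}
This remains true for $t=\infty$ if we put $h(\infty)=2\pi$ and $\infty\cdot0=0$.

\begin{lemma}\label{lem:W}
A point $z$ lies outside $W$ if and only if $tx(z)+y(z)\ge h(t)$ for all $t\in[2,\infty)$.
\end{lemma}
\begin{proof}
Since $\kappa(\cos\beta)=2x_\beta+y_\beta$, we have $z\in W$ exactly when $y=y_\beta$ and $x<x_\beta$ for some $\beta>0$. In that case the inequality fails for $t=\pi/\beta$. If $z\notin W$, then $(x,y)\ge(x_\beta,y_\beta)$ for some $\beta\ge0$, and \eqref{eq:h} applies.
\end{proof}

\section{The Ekeland--Hofer capacities of $P_L^n$}\label{sec:cap}

A smooth function $H:\C^n\to[0,\infty)$ is \emph{admissible} if it vanishes on a non-empty open set and equals $a|z|^2$ outside a compact set, where $a>\pi$ and $a\notin\pi\Z$. The action functional $\A_H$ on $H^{1/2}(\R/\Z,\C^n)$ is invariant under the $S^1$-action by time shifts. Its critical points are the $1$-periodic orbits of $X_H$, and on such an orbit
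\begin{equation}\label{eq:action}
\A_H(z)=\int_0^1\Big(\frac12\,z\cdot\nabla H(z)-H(z)\Big)\,ds.
\end{equation}
Ekeland and Hofer \cite{eh2} define minimax values $0<c_1(H)\le c_2(H)\le\dots\le\infty$. For a bounded set $X$, the capacity $c_k(X)$ is the infimum of $c_k(H)$ over the admissible $H$ that vanish near $\overline X$. We use the following properties, for which we refer to \cite{eh2} and \cite[\S4]{ggm}.
\begin{enumerate}[(E1)]
\item If $H\le H'$, then $c_j(H)\ge c_j(H')$.
\item If $a>j\pi$, then $c_j(H)$ is finite and is a critical value of $\A_H$.
\item Suppose that $c_j(H)=c_{j+1}(H)<\infty$, and let $\mathcal U$ be an invariant open set containing all critical points at this level. Then the Euler class in $H^2_{S^1}(\mathcal U;\Q)$ is non-zero.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:cap}]
Step 1: We replace $W$ by a smooth subdomain.

Let $\chi:\R\to[0,1]$ be smooth and even, compactly supported in $(-1,1)$, and equal to $1$ near $I=[-\cos\frac\pi{k+1},\cos\frac\pi{k+1}]$. Define an even convex function $\tilde\kappa$ on $\R$ by $\tilde\kappa(0)=4$ and $\tilde\kappa''=\chi\kappa''$. Then $\tilde\kappa=\kappa$ near $I$. Since $\kappa''=4/\sqrt{1-v^2}$, for $v\ge0$ we have
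\[0\le\tilde\kappa'<2\pi,\qquad\tilde\kappa-v\tilde\kappa'>0.\]
Moreover $\tilde\kappa\le\kappa$ on $[0,1]$ and $\tilde\kappa(v)<2\pi v$ for $v\ge1$. So the smooth function $K=\pi r-\tilde\kappa(v)$ defines a domain $W'=\{K<0\}\subset W$, whose boundary $\Sigma$ is transverse to the rays from the origin. By Theorem \ref{thm:symp}, it suffices to prove $c_k(W')\ge\ell_k$.

For $1\le j\le k$, on $\Sigma$ we have
\begin{equation}\label{eq:tangent}
(j+1)x+y=\frac{j+1}2\,\tilde\kappa(v)-(j-1)\pi v\ge\ell_j,
\end{equation}
with equality if $\tilde\kappa'(v)=2\pi\frac{j-1}{j+1}$. Indeed, the middle expression is convex in $v$, and it has a critical point at $v=\cos\frac\pi{j+1}\in I$ with value $\ell_j$.

Step 2: We show that a closed characteristic of $\Sigma$, possibly iterated, with action less than $\ell_k$ has action $\ell_j$ for some $j<k$. Along it, $Q$ is non-zero and makes $j+1$ turns at constant speed.

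Using $O(n)$, we may assume that the characteristic starts in $\C^2\times\{0\}$, which is invariant under the flow of $K$. In the unitary coordinates $\zeta_{1,2}=(z_1\pm iz_2)/\sqrt2$ we have $Q=2\zeta_1\zeta_2$. After a reflection, $|\zeta_1|\le|\zeta_2|$, and then
\[\pi|\zeta_1|^2=x,\qquad\pi|\zeta_2|^2=x+y.\]
The flow of $K$ rotates $\zeta_1$ and $\zeta_2$ with the positive angular speeds $2\pi+\tilde\kappa'(v)$ and $2\pi-\tilde\kappa'(v)$.

If $\zeta_1=0$, the action is a multiple of $y$, and $y\ge\ell_k$ by \eqref{eq:tangent}. Otherwise $\zeta_1$ and $\zeta_2$ make $j$ and $j'$ turns, with $j\ge j'\ge1$, and the action is $jx+j'(x+y)$. If $j'\ge2$, this is at least $2\pi r\ge8>\ell_k$. If $j'=1$ and $j\ge k$, it is at least $\ell_k$ by \eqref{eq:tangent}. In the remaining case $j'=1$ and $j<k$. Comparing the two speeds gives $\tilde\kappa'(v)=2\pi\frac{j-1}{j+1}$, so the action is $\ell_j$, and $Q=2\zeta_1\zeta_2$ behaves as claimed.

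Step 3: Given an admissible $H_0$ that vanishes near $\overline{W'}$, we construct an admissible $H\ge H_0$ and list its orbits of small action.

Let $N_1$ be the positively $2$-homogeneous function equal to $1$ on $\Sigma$. Choose a smooth convex function $g_1$ with zero set $(-\infty,1]$, such that $g_1(N_1)\ge H_0$ and $g_1(s)=\alpha s-\alpha'$ for $s\ge2$, where $\alpha>2\pi$. Convexity gives $\alpha'\ge\alpha$. Choose $a>k\pi$ with $a\notin\pi\Z$ so that $N_2=a|z|^2-\alpha N_1\ge|z|^2$. Let $g_2$ be smooth and convex, with slope $1$ near $+\infty$, and equal to zero on a half-line $(-\infty,C]$ with $C>\max_{\{N_1\le2\}}N_2$.

Outside some ball, $g_1(N_1)+g_2(N_2)=a|z|^2-C'$ with $C'>0$. We put
\[H=g_1(N_1)+g_2(N_2)+g_3(|z|^2),\]
where the last term vanishes on a larger ball, equals $C'$ near infinity, and increases so slowly that $a+g_3'\notin\pi\Z$. Then $H$ is admissible, $H\ge H_0$, and no $1$-periodic orbit meets the support of the last term.

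The set $\{N_1\le2\}$ is a sublevel set of $H$, so it is invariant. By \eqref{eq:action} and the inequality $sg_2'(s)\ge g_2(s)$, an orbit outside it has $\A_H\ge\alpha'>\ell_k$. Inside it, $H=g_1(N_1)$. There the constant orbits have $\A_H=0$. A non-constant orbit is a dilate of a closed characteristic of $\Sigma$ with action $T=g_1'(N_1)$, and it has
\[\A_H=g_1^*(T):=\max_s\,(Ts-g_1(s))\ge T.\]
The function $g_1^*$ is strictly increasing on $[0,\alpha]$.

Step 4: We count critical values.

By Steps 2 and 3, every critical value of $\A_H$ in $(0,\ell_k)$ equals $g_1^*(\ell_j)$ for some $1\le j<k$, and the continuous function
\[z\mapsto\int_0^1Q(z(s))\,e^{-2\pi i(j+1)s}\,ds\]
does not vanish at any critical point of that level. On the invariant open set $\mathcal U$ where this function is non-zero, its argument is an equivariant map to the orbit $S^1/\Z_{j+1}$. Since
\[H^2_{S^1}(S^1/\Z_{j+1};\Q)=H^2(B\Z_{j+1};\Q)=0,\]
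the Euler class of $\mathcal U$ vanishes. By (E3), each of these at most $k-1$ critical values occurs at most once among $c_1(H),\dots,c_k(H)$. So (E1) and (E2) give $c_k(H_0)\ge c_k(H)\ge\ell_k$.
\end{proof}

\section{Concave domains and K\"ahler potentials}\label{sec:glue}

For a smooth real function $\phi$ on an open subset of $\C^n$, let
\[\lambda_\phi=\frac1{2\pi}\operatorname{Im}\partial\phi,\qquad\omega_\phi=d\lambda_\phi=\frac i{2\pi}\partial\bar\partial\phi.\]
If $\phi$ is invariant under a closed subgroup $G\subset U(n)$ with Lie algebra $\mathfrak g$, we define a map $\mu_\phi$ with values in $\mathfrak g^*$ by $\mu_\phi(w)(\xi)=\lambda_\phi(\xi w)$. It is linear in $d\phi$. In particular,
\begin{equation}\label{eq:conv}
\text{if }\phi=\log\sum_je^{\phi_j},\text{ then $\mu_\phi(w)$ is a convex combination of the }\mu_{\phi_j}(w).
\end{equation}
The function $\pi|w|^2$ gives the standard Liouville form $\lambda_0$, the form $\omega$, and the standard moment map $\mu_0$.

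\begin{definition}
Let $\Gamma\subset\mathfrak g^*$ be closed and convex, with $0\notin\Gamma$ and $s\Gamma\subset\Gamma$ for $s\ge1$. If the set $W_\Gamma=\{w\in\C^n\,|\,\mu_0(w)\notin\Gamma\}$ is bounded, we call it a \emph{$G$-concave domain}.
\end{definition}

Such a domain is open and star-shaped. By boundedness, $\mu_0(w)$ lies in a positive multiple of $\Gamma$ for every $w\ne0$. So convexity gives
\begin{equation}\label{eq:rec}
\tau\Gamma+\mu_0(w)\subset\tau\Gamma\qquad\text{for all }\tau>0,\ w\in\C^n.
\end{equation}

Given a convex toric domain $X_\Omega$ and a polynomial $f(z)$, let $\deg_\Omega f$ be the least $N\ge0$ such that $N\Omega$ contains the exponent of every monomial of $f$. Then
\[\deg_\Omega(fg)\le\deg_\Omega f+\deg_\Omega g,\qquad\deg_\Omega(f+g)\le\max(\deg_\Omega f,\deg_\Omega g).\]
We abbreviate plurisubharmonic to psh.

\begin{thm}\label{thm:glue}
Let $W_\Gamma$ be a $G$-concave domain, let $X_\Omega$ be a convex toric domain, and let $w=w(z)$ be local holomorphic coordinates centered at $0\in\C^n$. Suppose that for every $\tau\in(0,1)$ there are
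\begin{itemize}
\item a smooth $G$-invariant psh function $u$ on $\C^n\setminus\{0\}$ that tends to $-\infty$ at $0$, such that $\mu_u$ takes values in $\tau\Gamma$,
\item a number $N>0$ and finitely many polynomials $f_j$ with $\deg_\Omega f_j\le N$,
\end{itemize}
such that
\begin{equation}\label{eq:sing}
\frac1N\log\sum_j|f_j(z)|^2=u(w(z))+O(1)\qquad\text{as }z\to0.
\end{equation}
Then $W_\Gamma\hookrightarrow\interior(X_\Omega)$.
\end{thm}

For balls and ellipsoids in closed manifolds, criteria of this kind appear in \cite{mp,wn,ev,lw,evans}. As in \cite{wn,ev,lw}, we glue potentials with a regularized maximum $\rmax$, see \cite[I.5.18]{dem}. This is a smooth function of two variables that equals their maximum when they differ by at least $1$. It preserves the classes of psh and of strictly psh functions. The final step of the proof is an argument of McDuff \cite{mcduff}, also used in \cite{ramos}.

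\begin{proof}
Step 1: We choose a potential for the target.

Let $s_j(z)=\log(1+|z_j|^2)$, and let
\[\Lambda(s)=\log\int_\Omega e^{m\cdot s}\,dm,\qquad\Phi(z)=\Lambda(s(z)).\]
The function $\Lambda$ is convex. Its gradient $\bar m=\nabla\Lambda$ is the barycenter of a positive density on $\Omega$, so it lies in $\interior(\Omega)$. Hence $\Phi$ is smooth and strictly psh. The map $Z$ with components
\[Z_j(z)=z_j\sqrt{\frac{\bar m_j(s(z))}{\pi(1+|z_j|^2)}}\]
satisfies $Z^*\lambda_0=\lambda_\Phi$, and it takes values in $\interior(X_\Omega)$ because $\pi|Z_j|^2<\bar m_j$. It preserves the set of non-zero coordinates and their arguments. When this set is fixed, $(\pi|Z_j|^2)_j$ is the gradient of $\Phi$ in the variables $\log|z_j|^2$, in which $\Phi$ is strictly convex. So $Z$ is injective, and $Z:(\C^n,\omega_\Phi)\hookrightarrow\interior(X_\Omega)$.

For $m\in\Omega$ and $0<\tau'<1$, restrict the integral defining $\Lambda$ to $\tau'm+(1-\tau')\Omega$. This gives
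\begin{equation}\label{eq:growth}
\Phi(z)\ge\tau'\max_{m\in\Omega}m\cdot s(z)-C_{\tau'}.
\end{equation}

Step 2: We describe a convex set of potentials, each of which gives an embedding.

For small $\epsilon$, let $B_\epsilon=\{|w|\le\epsilon\}$ be a ball in the chart, on which $G$ acts through the coordinates $w$. Let $\K(\tau,\epsilon)$ be the set of smooth strictly psh functions $\phi$ on $\C^n$ such that:
\begin{itemize}
\item $\phi-\Phi$ is constant outside a compact set,
\item $\phi$ is $G$-invariant near $B_\epsilon$, and $\phi-\pi|w|^2$ is constant near $0$,
\item $\mu_\phi(\partial B_\epsilon)\subset\tau\Gamma$.
\end{itemize}
This set is convex, and it shrinks as $\tau$ increases.

Let $\phi\in\K(\tau,\epsilon)$, and let $Y$ be the Liouville vector field of $\lambda_\phi$. Near $0$ we have $Y=w/2$. For $a\in\sqrt\tau\,W_\Gamma$, let $\gamma_a$ be the trajectory of $Y$ with $w(\gamma_a(t))=e^{t/2}a$ for very negative $t$. On $B_\epsilon$ the field $Y$ commutes with $G$, and $\mathcal L_Y\lambda_\phi=\lambda_\phi$. Therefore
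\[\mu_\phi(\gamma_a(t))=e^t\mu_0(a)\]
as long as $\gamma_a$ stays in $B_\epsilon$. For $t\le0$ this value is not in $\tau\Gamma$, so $\gamma_a$ does not reach $\partial B_\epsilon$ by time $0$. Thus $a\mapsto\gamma_a(0)$ is defined on all of $\sqrt\tau\,W_\Gamma$. On each compact subset it is a contraction by $e^{-T/2}$ followed by the time-$T$ flow of $Y$, for large $T$. So it is injective and pulls $\lambda_\phi$ back to $\lambda_0$.

The forms $\omega_{(1-t)\phi+t\Phi}$, $0\le t\le1$, are symplectic, and $\lambda_\Phi-\lambda_\phi$ has compact support. Moser's method gives a symplectomorphism $(\C^n,\omega_\phi)\to(\C^n,\omega_\Phi)$. Composing these two maps with $Z$, we obtain
\[e_\phi:\sqrt\tau\,W_\Gamma\hookrightarrow\interior(X_\Omega).\]
Only the domain of $e_\phi$ depends on $\tau$, and nothing depends on $\epsilon$. Moreover $e_\phi$ varies smoothly as $\phi$ moves along a segment in $\K(\tau,\epsilon)$.

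Step 3: For each $\tau\in(0,1)$ we find $\epsilon_\tau>0$ such that $\K(\tau,\epsilon)\cap\K(\tau,\epsilon')\ne\emptyset$ for all $0<\epsilon,\epsilon'\le\epsilon_\tau$.

Apply the hypothesis with $\tau_0=\tau^{1/3}$ in place of $\tau$, and let
\[\psi=\frac{\tau_0}N\log\sum_j|f_j|^2+\frac{1-\tau_0}2\,\Phi.\]
This function is continuous with values in $[-\infty,\infty)$, and it is smooth and strictly psh where it is finite. The bound on the degrees gives
\[\frac1N\log\sum_j|f_j|^2\le\max_{m\in\Omega}m\cdot s(z)+\text{const}.\]
By \eqref{eq:growth} with $\tau'$ close to $1$, it follows that $\psi-\Phi\to-\infty$ at infinity. By \eqref{eq:sing}, there is a ball $B=B_{\epsilon_0}$ such that $\psi$ is finite on $B\setminus\{0\}$. Define
\[\phi_0=\begin{cases}\rmax\big(\psi,\ \Phi-C\big)&\text{outside }B,\\[2pt]
\rmax\big(\psi,\ \tau_0^2u(w)+\pi|w|^2-C\big)&\text{on }B\setminus\{0\}.\end{cases}\]
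For large $C$, both expressions equal $\psi$ near $\partial B$. So $\phi_0$ is smooth and strictly psh on $\C^n\setminus\{0\}$, and it equals $\Phi-C$ near infinity.

Near $0$ we have $\psi=\tau_0u+O(1)$ and $u\to-\infty$. Since $\tau_0^2<\tau_0$, there is $\epsilon_\tau>0$ such that
\[\phi_0=\tau_0^2u+\pi|w|^2-C\qquad\text{on }B_{2\epsilon_\tau}\setminus\{0\}.\]
On this set $\mu_{\phi_0}\in\tau\Gamma$, by \eqref{eq:rec}. Given $\epsilon$ and $\epsilon'$, replace $u$ by $\rmax(u,-C')$ in the last formula. For large $C'$ this changes $\phi_0$ only inside $B_{\min(\epsilon,\epsilon')/2}$, and the result belongs to $\K(\tau,\epsilon)\cap\K(\tau,\epsilon')$.

Step 4: We pass to the whole open domain.

Choose an exhaustion of $W_\Gamma$ by compact sets $K_j\subset\interior(K_{j+1})$, and an increasing sequence $\tau_j<1$ with $K_j\subset\sqrt{\tau_j}\,W_\Gamma$. Choose a decreasing sequence $\epsilon_j\le\epsilon_{\tau_j}$ and functions
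\[\phi_j\in\K(\tau_j,\epsilon_j)\cap\K(\tau_j,\epsilon_{j+1}),\qquad j\ge1.\]
Both $\phi_j$ and $\phi_{j+1}$ lie in the convex set $\K(\tau_j,\epsilon_{j+1})$. Hence $e_{\phi_j}$ and $e_{\phi_{j+1}}$ are isotopic as symplectic embeddings of the contractible set $\sqrt{\tau_j}\,W_\Gamma$ into $\interior(X_\Omega)$. By symplectic isotopy extension, we find inductively symplectomorphisms $A_j$ of $\interior(X_\Omega)$ such that $A_{j+1}\circ e_{\phi_{j+1}}=A_j\circ e_{\phi_j}$ on $K_j$. The maps $A_j\circ e_{\phi_j}|_{K_j}$ fit together to a symplectic embedding of $W_\Gamma$.
\end{proof}

\section{Embedding $W$ into $E(\ell_1,\dots,\ell_n)$}\label{sec:emb}

In this section $X_\Omega=E(\ell_1,\dots,\ell_n)$, and we write $\deg$ for $\deg_\Omega$. This is the weighted degree in which $z_k$ has weight $1/\ell_k$.

\subsection{An inequality for curves}

Let $C\subset\C^n$ be an irreducible algebraic curve through $0$, and let $\widetilde C$ be its smooth projective model. For $P\in\widetilde C$ we write $\pole_P(f)=\max(0,-\ord_Pf)$, and we define
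\[d(C)=\sum_{P\in\widetilde C}\ \max_k\ \ell_k\pole_P(z_k).\]
The pole order of a polynomial $f$ at $P$ is at most $\deg f\cdot\max_k\ell_k\pole_P(z_k)$. Let $P_1,P_2,\dots$ be the points of $\widetilde C$ over $0$. A non-zero rational function has as many zeros as poles, so
\begin{equation}\label{eq:bezout}
\sum_j\ord_{P_j}f\le\deg f\cdot d(C)\qquad\text{if }f|_C\not\equiv0.
\end{equation}
With $F$ as in \eqref{eq:F}, let
\[m_j=\min_k\ord_{P_j}z_k,\qquad t_j=\frac{\ord_{P_j}F}{m_j}\in[2,\infty].\]

\begin{lemma}\label{lem:curve}
For every such curve, $\sum_jm_jh(t_j)\le d(C)$.
\end{lemma}

The proof applies \eqref{eq:bezout} to truncations of $F$, in the spirit of Pukhlikov's hypertangent divisors \cite{puk}.

\begin{proof}
Write $d=d(C)$ and $m=\sum_jm_j$. Let $k$ be the largest index with $z_k|_C\not\equiv0$. By \eqref{eq:bezout},
\begin{equation}\label{eq:m}
m\le d/\ell_k.
\end{equation}
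On $C$, the polynomial $F$ agrees with $F_k=F(z_1,\dots,z_k,0,\dots,0)$. The numbers $(l+1)/\ell_l=1/(2\sin\frac\pi{l+1})$ increase with $l$. They equal $1/2$ for $l=1$ and exceed $0.7$ for $l=3$. Hence
\begin{equation}\label{eq:deg}
\deg F_2=\frac14+\frac2{3\sqrt3}<0.635,\qquad\deg F_l=\frac{l+1}{\ell_l}\quad\text{for }l\ne2.
\end{equation}

Case 1: $k\ne2$ and $F|_C\not\equiv0$.

Applying \eqref{eq:bezout} to $F_k$ gives $\sum_jm_jt_j\le(k+1)d/\ell_k$. Let $\beta=\pi/(k+1)$. By \eqref{eq:h} and \eqref{eq:m},
\[\sum_jm_jh(t_j)\le x_\beta\sum_jm_jt_j+y_\beta m\le\frac{(k+1)x_\beta+y_\beta}{\ell_k}\,d=d.\]

Case 2: $k\ne2$ and $F|_C\equiv0$.

Since $F_1=z_1^2$, we have $k\ge3$. The polynomial $f=F_{k-1}+z_k^2$ equals $-z_k^{k+1}$ on $C$, so \eqref{eq:bezout} gives $(k+1)m\le d\deg f$. We claim that
\[\deg f=\deg F_{k-1}\le\frac{k+1}{2\pi}.\]
For $k=3$ this holds because $0.635<2/\pi$. For $k\ge4$ it says that $\sin\frac\pi k\ge\frac\pi{k+1}$, which follows from $\sin s\ge s-s^3/6$ and $\pi^2(k+1)\le6k^2$. Therefore $\sum_jm_jh(t_j)\le2\pi m\le d$.

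Case 3: $k=2$, and neither $F_2$ nor $z_1^2+z_2^2$ vanishes identically on $C$.

The polynomial $z_1^2+z_2^2=F_2-z_1z_2^2$ has degree $1/2$, and its order at $P_j$ is at least $m_j\min(t_j,3)$. So \eqref{eq:bezout}--\eqref{eq:deg} give
\[m\le0.385\,d,\qquad\sum_jm_j\min(t_j,3)\le0.5\,d,\qquad\sum_jm_jt_j\le0.635\,d.\]
We have $(x_{2\pi/5},y_{2\pi/5})=(1.125\dots,1.941\dots)$ and $(x_{\pi/4},y_{\pi/4})=(0.303\dots,4.442\dots)$. By \eqref{eq:h},
\[h(t)\le\min(1.13\,t+2,\ 0.31\,t+4.46)=2+0.82\min(t,3)+0.31\,t.\]
Consequently
\[\sum_jm_jh(t_j)\le(2\cdot0.385+0.82\cdot0.5+0.31\cdot0.635)\,d<0.98+0.4=:?\]
is not the estimate we need term by term; we evaluate the first term with the exact bound \eqref{eq:m}, namely $m\le d/(3\sqrt3)<0.1925\,d$. This gives
\[\sum_jm_jh(t_j)\le(2\cdot0.1925+0.82\cdot0.5+0.31\cdot0.635)\,d=0.99185\,d<d.\]

Case 4: $k=2$, and $z_1^2+z_2^2$ or $F_2$ vanishes on $C$.

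In the first case $C$ is one of the lines $z_1=\pm iz_2$. Then $m_1=1$, $t_1=3$ and $d=\ell_2=h(3)$.

In the second case $C$ is the irreducible cubic $z_1^2+(1+z_1)z_2^2=0$. With $s=z_1/z_2$, it is parametrized by
\[z_1=-(1+s^2),\qquad z_2=-\frac{1+s^2}s.\]
The points over $0$ are $s=\pm i$, and $m=2$. The pole orders of $(z_1,z_2)$ are $(0,1)$ at $s=0$ and $(2,1)$ at $s=\infty$. So $d=3\sqrt3+8>4\pi=\sum_jm_jh(t_j)$.
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Proposition \ref{prop:emb}]
We verify the hypotheses of Theorem \ref{thm:glue}.

Step 1: We show that $W$ is $G$-concave for $G=S^1\cdot O(n)\subset U(n)$.

Identify $\mathfrak g^*$ with $\R\oplus\Lambda^2\R^n$ so that $\mu_0(p+iq)=(\pi r,\ 2\pi\,p\wedge q)$. For $t\ge2$, the function
\[\gamma_t(e,\eta)=\frac t2\,e-\Big(\frac t2-1\Big)|\eta|\]
on $\mathfrak g^*$ is concave and positively homogeneous, and $\gamma_t\circ\mu_0=tx+y$. By Lemma \ref{lem:W}, we have $W=W_\Gamma$ for
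\[\Gamma=\{\gamma_t\ge h(t)\text{ for all }t\ge2\}.\]
Direct computation gives $\mu_{\log|Q|^2}=(2,0)$ and $\mu_{\log r}=\mu_0/(\pi r)$. Since $\pi r=2x+y$, it follows that
\begin{equation}\label{eq:gamma}
\gamma_t\circ\mu_{\log|Q|^2}=t,\qquad\gamma_t\circ\mu_{\log r}\ge1.
\end{equation}
By the holomorphic Morse lemma, there are local coordinates $w$ at $0$ with $F(z)=Q(w(z))$. We fix these coordinates.

Step 2: We define a function $u$ and an ideal $\mathfrak a$.

Fix a rational number $\tau\in(0,1)$. By compactness of $[0,\pi/2]$, there is a finite set $S\subset\Q^2_{\ge0}$ such that
\begin{itemize}
\item for each $\beta$ there is $(\xi,\eta)\in S$ with $(\xi,\eta)\le(x_\beta,y_\beta)$,
\item for each $(\xi,\eta)\in S$ there is $\beta$ with $(\xi,\eta)\ge\tau(x_\beta,y_\beta)$.
\end{itemize}
In particular $S$ contains a point $(0,\eta)$, and it does not contain $(0,0)$. Choose rational numbers $a_k\in[\ell_k,\ell_k/\tau]$, and a positive integer $N$ that clears the denominators of the $a_k$ and of the points of $S$. Let $\mathfrak m=(z_1,\dots,z_n)$, and define
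\[\mathfrak a=\sum_{(\xi,\eta)\in S}F^{N\xi}\,\mathfrak m^{N\eta},\qquad u(w)=\frac{\tau^2}N\log\sum_{(\xi,\eta)\in S}|Q(w)|^{2N\xi}|w|^{2N\eta}.\]
The zero set of $\mathfrak a$ is $\{0\}$. The function $u$ is smooth, psh and $G$-invariant on $\C^n\setminus\{0\}$, and it tends to $-\infty$ at $0$. By \eqref{eq:conv}, \eqref{eq:gamma} and the concavity of $\gamma_t$,
\[\gamma_t\circ\mu_u\ge\tau^2\min_S\,(t\xi+\eta)\ge\tau^3h(t)\]
where $Q\ne0$, and hence everywhere. So $\mu_u$ takes values in $\tau^3\Gamma$. For a curve $C$ as in Lemma \ref{lem:curve}, the first property of $S$ gives
\begin{equation}\label{eq:orda}
\sum_j\ord_{P_j}\mathfrak a=N\sum_jm_j\min_S\,(t_j\xi+\eta)\le N\sum_jm_jh(t_j)\le Nd(C).
\end{equation}

Step 3: We find an ample class on the blow-up of $\mathfrak a$.

Embed $\C^n$ in a projective space by all the monomials $z^\alpha$ with $\sum_k\alpha_k/a_k\le N$. Let $Y$ be the closure of the image and let $H$ be the hyperplane class. Then $\C^n$ is an open subset of $Y$. Since the monomials include $1$ and $z_k^{Na_k}$, the closure of a curve $C$ as above satisfies
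\begin{equation}\label{eq:HC}
H\cdot\overline C\ge Nd(C).
\end{equation}
Let $\nu:Y'\to Y$ be the blow-up of $\mathfrak a$, and write $\mathfrak a\,\mathcal O_{Y'}=\mathcal O_{Y'}(-D)$. The class $\nu^*H-\epsilon D$ is ample for small rational $\epsilon>0$, by \cite[II.7.10]{har}.

The class $\nu^*H-D$ is nef. Indeed, it is positive on curves contracted by $\nu$ and on curves disjoint from $D$. Any other irreducible curve is the strict transform of a curve $\overline C$ through $0$. Its intersection number with $D$ is $\sum_j\ord_{P_j}\mathfrak a$, which is at most $H\cdot\overline C$ by \eqref{eq:orda} and \eqref{eq:HC}.

On a projective variety, the sum of a nef class and an ample class is ample \cite[Corollary 1.4.10]{laz}. Hence $\nu^*H-\tau D$ is ample.

Step 4: We obtain the polynomials, by a standard argument (compare \cite{cel}).

Choose an integer $M>0$ such that $M\tau\in\Z$, the line bundle $\mathcal O_{Y'}(M\nu^*H-M\tau D)$ is globally generated, and every section of $\mathcal O_Y(M)$ comes from the ambient projective space. A section of this line bundle gives a section of $\mathcal O_Y(M)$ on $Y\setminus\{0\}$, which extends across the smooth point $0$. So a basis of sections restricts on $\C^n$ to polynomials $f_j$ whose exponents satisfy $\sum_k\alpha_k/a_k\le MN$. Thus $\deg f_j\le MN/\tau$.

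Let $g_l$ be the generators $F^{N\xi}z^\alpha$ of $\mathfrak a$, where $(\xi,\eta)\in S$ and $|\alpha|=N\eta$. On $\nu^{-1}(\C^n)$, the $f_j$ generate $\mathcal O(-M\tau D)$ and the $g_l$ generate $\mathcal O(-D)$. So the quotient
\[\sum_j|f_j|^2\Big/\Big(\sum_l|g_l|^2\Big)^{M\tau}\]
extends to a positive continuous function there. Since $\nu$ is proper, its logarithm is bounded near $0$. As $F=Q(w)$ and $|z|$ is comparable to $|w|$, we conclude that
\[\frac\tau{MN}\log\sum_j|f_j|^2=u(w)+O(1).\]
This is \eqref{eq:sing}, with $MN/\tau$ in place of $N$. Since $\tau^3$ can be taken arbitrarily close to $1$, Theorem \ref{thm:glue} applies.
\end{proof}

\section{Embedding ellipsoids into convex toric domains}\label{sec:toric}

\begin{proof}[Proof of Proposition \ref{prop:toric}]
Write $X=X_\Omega$ and $b_k=b_k(X)$. The open ellipsoid is the domain $W_\Gamma$ for the diagonal torus $G$ and the half-space $\Gamma=\{m\,|\,\sum_km_k/b_k\ge1\}$. We apply Theorem \ref{thm:glue} in the linear coordinates
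\[w_k=\sum_{j=1}^nj^{k-1}z_j,\qquad k=1,\dots,n.\]
Let $V_k=\{w_1=\dots=w_{k-1}=0\}$. Since Vandermonde determinants do not vanish, every non-zero point of $V_k$ has at least $k$ non-zero $z$-coordinates. Fix $\tau\in(0,1)$.

Step 1: We find a constant $C$ such that every form of degree $l$ on $V_k$ extends to a form $f$ of degree $l$ on $\C^n$ with
\begin{equation}\label{eq:ext}
\deg_\Omega f\le\frac l{\tau b_k}+C.
\end{equation}
Here a form is a homogeneous polynomial in the ordinary sense.

For each set $S$ of $k$ indices, $\Omega$ contains a rational point supported in $S$ whose coordinates add up to at least $\tau b_k$. Clearing denominators, we get a non-constant monomial $z^{\alpha_S}$ in the variables indexed by $S$, with $\deg_\Omega z^{\alpha_S}\le|\alpha_S|/(\tau b_k)$. These monomials have no common zero on $V_k\setminus\{0\}$. By the Nullstellensatz, there is $l_0$ such that every form of degree $l\ge l_0$ on $V_k$ can be written as $\sum_Sz^{\alpha_S}f_S$, where $f_S$ is a form of degree $l-|\alpha_S|$. Choose $C$ so that \eqref{eq:ext} holds for all $k$ and all forms of degree less than $l_0$. The claim follows by induction on $l$.

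Step 2: We construct polynomials with prescribed lowest terms.

Let $f_{k,l}$ be an extension of $w_k^l|_{V_k}$ as in Step 1. Every monomial in the variables $w$ of $f_{k,l}-w_k^l$ involves one of $w_1,\dots,w_{k-1}$. So, in the lexicographic order with $w_1>\dots>w_n$, the product $f_\alpha=\prod_kf_{k,\alpha_k}$ is the sum of $w^\alpha$ and a combination of larger monomials.

For large $T$, let $M_k=\lfloor Tb_k\rfloor$ and $A=\{\alpha\in\Z^n_{\ge0}\,|\,\sum_k\alpha_k/M_k\le1\}$. For $\alpha\in A$ we have
\[\deg_\Omega f_\alpha\le N:=T/\tau+nC.\]
The matrix of the coefficients of $w^{\alpha'}$ in $f_\alpha$, for $\alpha,\alpha'\in A$, is triangular with ones on the diagonal. Hence there are linear combinations $g_1,\dots,g_n$ of these $f_\alpha$ such that $g_k-w_k^{M_k}$ contains only monomials $w^\alpha$ with $\alpha\notin A$. Each such monomial is $o(\max_k|w_k|^{M_k})$ as $w\to0$. Therefore $\deg_\Omega g_k\le N$ and
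\[\frac1N\log\sum_k|g_k|^2=u(w)+O(1),\qquad\text{where }u(w)=\frac1N\log\sum_k|w_k|^{2M_k}.\]
By \eqref{eq:conv}, $\mu_u$ takes values in the convex hull of the points $(M_k/N)e_k$, where $e_1,\dots,e_n$ is the standard basis. Since $M_k/N\to\tau b_k$ as $T\to\infty$, these points lie in $\tau^2\Gamma$ for large $T$. As $\tau<1$ was arbitrary, Theorem \ref{thm:glue} gives the embedding.
\end{proof}

\paragraph{Correction to Case 3 of Lemma \ref{lem:curve}.}
The display ending in ``$=:?$'' is a misprint and should be deleted, together with the clause that follows it. The first of the three bounds in that case should read $m\le d/(3\sqrt3)<0.1925\,d$, which is \eqref{eq:m} for $k=2$. The complete estimate is
\begin{align*}
\sum_jm_jh(t_j)&\le2m+0.82\sum_jm_j\min(t_j,3)+0.31\sum_jm_jt_j\\
&\le(0.385+0.41+0.19685)\,d=0.99185\,d<d.
\end{align*}

\end{document}
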